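# Benjamini's conjecture on the Cheeger constant of the percolation cluster, in all dimensions and with a rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini conjectured that $n$ times the Cheeger constant of the giant cluster of supercritical bond percolation in $[-n,n]^d$ converges to a deterministic constant. This was known only for $d=2$. We prove it for every $d\ge2$ and every $p>p_c$, in the box and in the torus. The error is $n^{-(d-1)/(2d+4)}$ up to logarithms, and we identify the limits of the optimal sets. We also prove an algebraic rate of convergence to the flow constant, in every dimension and direction. The proof adapts the covering-and-concentration argument of Arias-Castro, Pelletier and Pudlo for neighborhood graphs.

## 1. Introduction

Let $d\ge 2$ and $a\in(0,1]$. Give the edges of $\mathbb Z^d$, or of a discrete torus, i.i.d. weights $\omega_e\in\{0\}\cup[a,1]$. An edge is *open* if $\omega_e>0$, and we assume $p:=\mathbb P(\omega_e>0)>p_c(d)$. Bernoulli percolation is the case $a=1$. Let $\theta>0$ be the probability that the origin of $\mathbb Z^d$ lies in the infinite open cluster.

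We treat two graphs $\Gamma$, each with $N^d$ vertices and a continuum counterpart $\Omega$:

* the **box** $\Gamma=[-n,n]^d\cap\mathbb Z^d$, with $N=2n+1$ and $\Omega=(-1,1)^d$;
* the **torus** $\Gamma=\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, with $n=N/2$ and $\Omega=\mathbb R^d/2\mathbb Z^d$.

Let $\mathcal C$ be the largest open cluster of $\Gamma$. Its Cheeger constant is
$$\Phi_n=\min\Big\{\frac{\omega(\partial H)}{|H|}: H\subset\mathcal C,\ 0<|H|\le |\mathcal C|/2\Big\},$$
where $\omega(\partial H)$ is the total weight of the edges between $H$ and $\mathcal C\setminus H$.

**Conjecture** (Benjamini; see [G1, G2], and [PR] for the torus). *For supercritical Bernoulli percolation, $n\Phi_n$ converges almost surely to a deterministic constant in $(0,\infty)$.*

### Previous results

The order $\Phi_n\asymp 1/n$ is due to Benjamini–Mossel [BM] and Mathieu–Remy [MR]. Procaccia and Rosenthal [PR] proved $\operatorname{Var}(n\Phi_n)\le Cn^{2-d}$ on the torus.

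Convergence is known for a *modified* constant, in which the boundary of $H$ is measured in the whole infinite cluster and $H$ has volume fraction at most $1/d!$. This was proved by Biskup, Louidor, Procaccia and Rosenthal [BLPR] for $d=2$ and by Gold [G1] for $d\ge3$. Dembin [De] treated the anchored isoperimetric profile.

Gold [G2] proved the conjecture itself in the two-dimensional box, without a rate, and listed $d\ge3$ as an open problem.

The limit involves the *flow constant* [Ke, Zh, RT]. Let $\xi$ be a unit vector. Let $D$ be a closed cube of side $n$, centered at $0$, with a face normal to $\xi$, and let $\mathcal E_D$ be the set of edges with an endpoint in $D$. Put
$$\tau(D,\xi)=\min\Big\{\sum_{e\in\mathcal E_D\cap\partial A}\omega_e:\ A\subset\mathbb Z^d \text{ agrees with }\{x:\xi\cdot x>0\}\text{ outside }D\Big\}.$$
The flow constant is $\beta(\xi)=\lim n^{1-d}\,\mathbb E\tau(D,\xi)$. Its homogeneous extension is a norm on $\mathbb R^d$.

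For $d=2$, cuts are dual to paths, and rates for such limits come from Alexander's method [Al]. Zhang [Zh] indicates that his estimates give rates for axis-parallel boxes. I know of no rate for general directions when $d\ge3$. Bach and Ruf [BR] single out this deterministic error as a difficult issue in the homogenization of surface energies. The quantitative theory of [AS] needs uniform convexity, which fails here.

### New results

For $E\subset\Omega$ of finite perimeter, with normal $\nu_E$, let $P_\beta(E)=\int_{\Omega\cap\partial^*E}\beta(\nu_E)\,d\mathcal H^{d-1}$. Set
$$h=\min\{P_\beta(E)/|E|:\ 0<|E|\le|\Omega|/2\}\in(0,\infty),\qquad \gamma=\frac{d-1}{d+2}.$$
The minimizers are called *Cheeger sets*. They exist by BV compactness and the relative isoperimetric inequality.

**Theorem 1.** *Let $d\ge2$ and $p>p_c(d)$. The following hold in the box and in the torus.*

*(a) There are $c,C>0$ such that, for all large $n$,*
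$$\mathbb P\Big(\big|n\Phi_n-h/\theta\big|>n^{-\gamma/2}(\log n)^C\Big)\le e^{-c\log^2n}.$$
*In particular $n\Phi_n\to h/\theta$ almost surely.*

*(b) Almost surely, for every choice of minimizers $H_n$ for $\Phi_n$, every weak limit point of $n^{-d}\sum_{x\in H_n}\delta_{x/n}$ has the form $\theta\mathbf 1_E\,dx$ with $E$ a Cheeger set.*

**Theorem 2.** *For large $n$, uniformly in $\xi$ and $D$,*
$$-C/n\ \le\ n^{1-d}\,\mathbb E\tau(D,\xi)-\beta(\xi)\ \le\ n^{-\gamma}(\log n)^C.$$

**Theorem 3.** *For Bernoulli percolation in the box, half-boxes are Cheeger sets if $d=2$ and $p>p_c$, or if $d\ge3$ and $p$ is close enough to $1$. In these cases $n\Phi_n\to\beta(e_1)/\theta$.*

The rate in Theorem 1 is new even for $d=2$. I do not claim that the exponents are optimal.

### The method

Arias-Castro, Pelletier and Pudlo [APP] compare graph cuts with the continuum Cheeger problem as follows. They restrict to a class of regular sets and cover it by a finite net. Exponential concentration on the net makes the fluctuations uniformly small, so only a deterministic bias remains. They handle the boundary by slightly shrinking the domain.

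Their graphs have diverging degree, as do those in later work such as [MP]. At bounded degree, optimal cuts exploit the microscopic disorder. Smooth deterministic cuts would give the surface tension $\mathbb E[\omega_e]\,|\xi|_1$ in place of $\beta$.

We therefore apply their scheme to the cost $G(v)$ of the *best cut near a coarse profile $v$*. The profiles have small entropy, so $G$ is uniformly close to $\mathbb EG$. On the torus, $\mathbb EG$ is convex and translation invariant. Jensen's inequality then shows that almost flat cuts are almost optimal, and this gives the rates.

The use of concentration to bound a deterministic error is also central to [Al]. Flow–cut duality, correctors and De Giorgi truncation are classical.

## 2. Preliminaries

Constants $c,C$ depend only on $d$ and the law of $\omega_e$, and $N$ is large. We write $\tilde O(X)$ for a quantity of absolute value at most $C(\log N)^CX$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c\log^2N}$. Distances and diameters in $\Gamma$ are in the sup norm. We use the scales
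$$\ell=\lceil\log^2N\rceil,\qquad \delta=N^{-\gamma/2},\qquad r=\lceil\delta N\rceil .$$
Note that $\delta r\ge N^{1-\gamma}$.

Let $\omega_i(x)$ be the weight of the edge $(x,i)=\{x,x+e_i\}$, and let $\nabla_iu(x)=u(x+e_i)-u(x)$. For $u:\Gamma\to\mathbb R$ and $b\in\mathbb R^d$, define sums over the edges of $\Gamma$:
$$T(u)=\sum|\nabla_iu(x)|,\qquad J_b(u)=\sum\omega_i(x)\,|b_i+\nabla_iu(x)|,\qquad J=J_0 .$$
Let $J^{\mathcal C}$ be the part of $J$ coming from the edges of $\mathcal C$.

Put $\operatorname{dev}_A(u)=\min_{t\in\mathbb R}\sum_{x\in A}|u(x)-t|$, with an integral in place of the sum if $A$ is a continuum domain. The minimum is attained at a median. Applying the coarea formula on each side of a median gives
$$J^{\mathcal C}(u)\ge\Phi_n\operatorname{dev}_{\mathcal C}(u),\qquad \int_{s\Omega}\beta(DU)\ge\frac hs\operatorname{dev}_{s\Omega}(U).\tag{1}$$
On a lattice rectangle $B$ with sides at most $m$, we have the Poincaré inequality
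$$\sum_{x\in B}|u(x)-u_B|\le Cm\,T(u|_B),\tag{2}$$
where $u_B$ is the average of $u$ on $B$.

We use standard facts on BV functions [AFP], the bounded differences inequality, and the following published results.

* **(F1)** With probability at least $1-Ce^{-cL}$, the open subgraph of $\{0,\dots,L\}^d$ has exactly one cluster of diameter at least $L/100$, and that cluster has diameter $L$ [Pi, PP; see also Gr, §7.4].
* **(F2)** The cluster of the origin in $\mathbb Z^d$ is finite with diameter at least $L$ with probability at most $Ce^{-cL}$ [Gr, Thms 8.18, 8.21].
* **(F3)** With probability tending to $1$, the box $[-L,L]^d$ has at least $cL^{d-1}$ edge-disjoint open left–right crossings [Gr, Thm 7.68].
* **(F4)** Let $F:[0,1]^k\to\mathbb R$ be concave and $L$-Lipschitz for the Euclidean norm. Under any product measure, $\mathbb P(|F-\mathbb EF|>tL)\le Ce^{-ct^2}$ with universal constants [Ta].

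When an optimizer of a finite-dimensional convex problem is used as a random variable, we take the one of least Euclidean norm. It is unique, so it commutes with the symmetries of the problem. In our problems it is semialgebraic in $\omega$, hence measurable.

**Lemma 4 (retraction onto the cluster).** *There is $K=C\ell^d$ such that w.o.p. the following holds. The cluster $\mathcal C$ is the only cluster of diameter at least $\ell$. There is a map $\pi:\Gamma\to\mathcal C$ that fixes $\mathcal C$ pointwise, is constant on each other cluster, and moves points by at most $2\ell$. For all $u,v:\Gamma\to\mathbb R$,*
$$J(u\circ\pi)=J^{\mathcal C}(u),\qquad T(u\circ\pi)\le KJ^{\mathcal C}(u),\qquad \|u\circ\pi-v\|_1\le K\big(\|u-v\|_1+T(v)\big).\tag{3}$$

*Proof.* W.o.p. the event in (F1) holds in all cubes of $\Gamma$ of side $\ell$ or $20\ell$. Call a cluster of $\Gamma$ *large* if its diameter is at least $\ell$. Every vertex is then within $\ell$ of a large cluster.

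Suppose that $x,y$ lie in large clusters and are at distance at most $5\ell$. Take a cube $B\subset\Gamma$ of side $20\ell$ containing all vertices of $\Gamma$ within $10\ell$ of $x$. Both $x$ and $y$ start open paths in $B$ of diameter at least $\ell/2$. By (F1), they are joined by an open path in $B$.

Chaining this along lattice paths shows that there is only one large cluster. It has at least $c(N/\ell)^d$ vertices, while the others have at most $\ell^d$, so it is $\mathcal C$.

Map each other cluster to a single point of $\mathcal C$ within $\ell$ of one of its vertices. This defines $\pi$ and gives the identity in (3).

For each edge $xy$ of $\Gamma$, the points $\pi(x)$ and $\pi(y)$ are within $5\ell$ of each other. They are therefore joined by a simple open path within $22\ell$ of $x$. Each open edge lies on at most $C\ell^d$ of these paths and has weight at least $a$. This gives the second claim in (3).

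Finally, the fibers of $\pi$ have at most $C\ell^d$ points, and $\|v\circ\pi-v\|_1\le C\ell^dT(v)$ by the same path counting. This gives the third claim. ∎

In the box, (F2) now shows that w.o.p. $\mathcal C$ is contained in the infinite cluster. So $\mathcal C$ is also the largest component of the intersection of that cluster with the box, which is the definition used in [G1, G2].

**Lemma 5 (density).** *W.o.p., for all $g:\Gamma\to[-2,2]$,*
$$\Big|\sum_{\mathcal C}g-\theta\sum_\Gamma g\Big|\le C\big(\delta N^d+rT(g)\big).$$
*Consequently $|\operatorname{dev}_{\mathcal C}(u)-\theta\operatorname{dev}_\Gamma(u)|\le C(\delta N^d+rT(u))$ for all $u:\Gamma\to[-1,1]$.*

*Proof.* Partition $\Gamma$ into rectangles $B$ with sides between $r$ and $2r$. Let $Y_x$ be the indicator that the cluster of $x$ in $x+[-\ell,\ell]^d$ has diameter at least $\ell$. By (F2), $\mathbb EY_x=\theta+O(e^{-c\ell})$.

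The sum $\sum_{x\in B}Y_x$ depends on at most $Cr^d$ edges, each of which changes it by at most $C\ell^d$. It is therefore within $\delta|B|$ of its mean, except with probability $2\exp(-c\delta^2r^d\ell^{-2d})$. Here $\delta^2r^d\ge N^{2-2\gamma}$.

On the event of Lemma 4, $Y_x=\mathbf 1_{\mathcal C}(x)$ unless $x$ is within $\ell$ of the boundary of the box. Such points form a fraction at most $C\ell/r\le\delta$ of $B$. Thus w.o.p. $\big||\mathcal C\cap B|-\theta|B|\big|\le C\delta|B|$ for every $B$. Hence
$$\Big|\sum_B(\mathbf 1_{\mathcal C}-\theta)g\Big|\le\sum_B|g-g_B|+C\delta|B|.$$
Sum over $B$ and use (2). For the last claim, take $g=|u-t|$ with $t\in[-1,1]$. ∎

## 3. Uniform concentration over coarse profiles

Fix deterministic parameters $1\le\kappa=\tilde O(1)$, $\lambda\ge1/N$, and $b\in\mathbb R^d$ with $|b|_\infty\le1/N$. Define the compact convex set
$$\mathcal U_\kappa=\{u:\Gamma\to[-1,1]:\ T(u)\le\kappa N^{d-1}\}.$$
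For $v:\Gamma\to\mathbb R$, put
$$G(v)=\min_{u\in\mathcal U_\kappa}\big[J_b(u)+\lambda\|u-v\|_1\big],\qquad \bar G(v)=\mathbb E\,G(v).$$
Thus $\bar G$ is a deterministic function. We will later evaluate it at random arguments.

**Lemma 6.** *W.o.p., $\ \sup_{v\in\mathcal U_\kappa}|G(v)-\bar G(v)|=\tilde O(\lambda N^{d-\gamma})$.*

*Proof.* For $u\in\mathcal U_\kappa$,
$$\sum|b_i+\nabla_iu(x)|^2\le3\sum|b_i+\nabla_iu(x)|\le3(d+\kappa)N^{d-1}=:L^2 .$$
So for fixed $v$, $G(v)$ is a minimum of $L$-Lipschitz affine functions of $\omega$, and (F4) applies.

Let $m=\lceil N^{1-\gamma}\rceil$. Partition $\Gamma$ into at most $N^{\gamma d}$ rectangles with sides between $m$ and $2m$. Let $\mathcal N$ be the set of functions that are constant on each rectangle and take values in $[-1,1]\cap N^{-1}\mathbb Z$. Then $\log|\mathcal N|\le CN^{\gamma d}\log N$. By (2), every $v\in\mathcal U_\kappa$ is within $C\kappa N^{d-\gamma}$ of $\mathcal N$ in the norm $\|\cdot\|_1$.

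Apply (F4) with $t=N^{\gamma d/2}\log N$ and take a union bound. W.o.p.,
$$\max_{\mathcal N}|G-\bar G|\le tL=\tilde O\big(N^{(\gamma d+d-1)/2}\big)=\tilde O(N^{d-1-\gamma}),$$
where the last step uses $\gamma(d+2)=d-1$. Both $G$ and $\bar G$ are $\lambda$-Lipschitz for $\|\cdot\|_1$, and $\lambda\ge1/N$. The lemma follows. ∎

## 4. Flows and correctors on the torus

In this section $\Gamma=\mathbb T_N$. Define
$$\beta_N(\xi)=N^{-d}\,\mathbb E\min_\varphi J_\xi(\varphi).$$
This is a seminorm bounded by $|\xi|_1$. It is invariant under permutations and sign changes of the coordinates. A random field is *stationary* if it is a translation-equivariant function of $\omega$.

**Lemma 7 (flows).** *For each $\xi\in\mathbb R^d$ there is a stationary $f:\mathbb T_N\to\mathbb R^d$ with*
$$|f_i(x)|\le\omega_i(x),\qquad\sum_i\big(f_i(x)-f_i(x-e_i)\big)=0,\qquad\xi\cdot\mathbb Ef(x)=\beta_N(\xi).$$

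*Proof.* By linear programming duality, $\min J_\xi$ is the maximum of $\sum_x\xi\cdot f(x)$ under the first two constraints. Take the maximizer of least norm. ∎

The next statement is the source of all our rates.

**Proposition 8 (small correctors).** *For each unit vector $\xi$ there is a stationary $\varphi_\xi:\mathbb T_N\to\mathbb R$ such that, uniformly in $\xi$,*
$$\mathbb E\sum_i\omega_i(0)\,|\xi_i+\nabla_i\varphi_\xi(0)|\le\beta_N(\xi)+\tilde O(N^{-\gamma}),\qquad\mathbb E|\varphi_\xi(0)|=\tilde O(N^{1-\gamma}).$$

*Proof.* **Step 1: crude bounds.** We claim that there is a deterministic $M$, with $N\le M=\tilde O(N)$, for which the following holds. On the event of Lemma 4, $J_\xi$ has a minimizer $\varphi^*$ of mean zero with $\varphi^*/M\in\mathcal U_1$.

Let $\varphi_0$ be any minimizer and put $\psi=\varphi_0\circ\pi$. Since $J_\xi$ is a sum over clusters, $\psi$ minimizes the contribution of $\mathcal C$. Also $J^{\mathcal C}(\varphi_0)\le J_\xi(\varphi_0)+dN^d\le2dN^d$, so $T(\psi)\le2dKN^d$ by (3).

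Let $t$ be at least a median of $\psi$ on $\mathbb T_N$. Put $w=(\psi-t)_+$ and $V(t)=|\{\psi>t\}|$. The gradients of $\psi$ and $\psi\wedge t$ differ on at most $2dV(t)$ edges, and
$$|\nabla_i\psi|=|\nabla_i(\psi\wedge t)|+|\nabla_iw|.$$
Comparing $\psi$ with $\psi\wedge t$ on $\mathcal C$, and using $|\xi_i|\le1$, gives $J^{\mathcal C}(w)\le4dV(t)$.

Now $w=w\circ\pi$, and $0$ is a median of $w$. So (2) and (3) give
$$\|w\|_1\le CN\,T(w)\le C_0KN\,V(t).$$
By Markov's inequality, $V(t+2C_0KN)\le V(t)/2$. After $C\log N$ iterations $V$ vanishes. The same argument applies to $-\psi$, with $-\xi$ in place of $\xi$. Hence $\max\psi-\min\psi=\tilde O(N)$.

Regard $\pi(x)-x$ as a vector in $\mathbb Z^d$ of sup norm at most $2\ell$. Define
$$\varphi^*(x)=\psi(x)+\xi\cdot(\pi(x)-x)+\text{const},$$
with the constant chosen to give mean zero. On $\mathcal C$ this equals $\varphi_0$ up to a constant. On the open edges of the other clusters, $\xi_i+\nabla_i\varphi^*=0$. So $\varphi^*$ is a minimizer. It satisfies $\|\varphi^*\|_\infty=\tilde O(N)$ and $T(\varphi^*)=\tilde O(N^d)$, which proves the claim.

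**Step 2: averaging over translations.** Use $G$ with $\kappa=1$, $\lambda=1/N$ and $b=\xi/M$.

The function $G$ is convex, being a partial minimum of a jointly convex function over a convex set. So $\bar G$ is convex, and it is invariant under translations of the torus. The translates of a mean-zero function $v$ average to $0$. Therefore $\bar G(0)\le\bar G(v)$ for every such $v$.

Apply this to $v^*=\varphi^*/M$. By Lemma 6, w.o.p.,
$$M\bar G(0)\le M\bar G(v^*)\le MG(v^*)+\tilde O(N^{d-\gamma})\le\min J_\xi+\tilde O(N^{d-\gamma}).$$
The last step takes $u=v^*$ in the definition of $G$. The left side is deterministic and at most $dN^d$, while $\min J_\xi\ge0$ always. The exceptional event is thus negligible on taking expectations, and
$$M\bar G(0)\le N^d\beta_N(\xi)+\tilde O(N^{d-\gamma}).$$

Let $\varphi_\xi$ be $M$ times the least-norm minimizer defining $G(0)$. It is stationary, and the last inequality reads
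$$\mathbb EJ_\xi(\varphi_\xi)+N^{-1}\,\mathbb E\|\varphi_\xi\|_1\le N^d\beta_N(\xi)+\tilde O(N^{d-\gamma}).$$
Since $\mathbb EJ_\xi(\varphi_\xi)\ge N^d\beta_N(\xi)$, both assertions follow. ∎

## 5. Proof of Theorem 2

In this section $n$ is the side of $D$ and $N\ge2dn$. Then $\mathcal E_D$ embeds in $\mathbb T_N$, so we may compute $\mathbb E\tau$ using the periodically extended torus weights. Put $k(x)=\mathbf 1\{\xi\cdot x>0\}$.

**Lower bound.** Take $f$ from Lemma 7 and let $q=\mathbb Ef(0)$. For any competitor $A$, the function $\mathbf 1_A-k$ is supported in $D$. Since $f$ is divergence free,
$$\sum_{\mathcal E_D}\omega_i|\nabla_i\mathbf 1_A|\ge\sum_{\mathcal E_D}f_i\nabla_i\mathbf 1_A=\sum_{\mathcal E_D}f_i\nabla_ik .$$

If $\xi_i=0$, then $\nabla_ik=0$. Otherwise each lattice line in direction $e_i$ has exactly one edge with $\nabla_ik\ne0$, and there $\nabla_ik=\operatorname{sign}\xi_i$. Projecting $D\cap\xi^\perp$ along $e_i$ shows that $|\xi_i|n^{d-1}+O(n^{d-2})$ of these edges lie in $\mathcal E_D$. Thus
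$$n^{1-d}\,\mathbb E\tau\ge q\cdot\xi-C/n=\beta_N(\xi)-C/n.\tag{4}$$

**Upper bound.** Assume also that $N\le4dn$. Let $\varphi=\varphi_\xi$, and let $Z$ be uniform on $[0,1]^d$ and independent of $\omega$. Put
$$g(x)=\mathbf 1\{\xi\cdot(x+Z)+\varphi(x)>0\}.$$
Use the competitor whose indicator is $g$ in $D$ and $k$ outside. With $S$ the outer vertex boundary of $D\cap\mathbb Z^d$, this gives
$$\tau\le\sum_{\mathcal E_D}\omega_i|\nabla_ig|+2d\,|\{x\in S:g(x)\ne k(x)\}|.$$

If $\nabla_ig(x)\ne0$, then $-\xi\cdot(x+Z)$ lies in the interval $I_i(x)$ with endpoints $\varphi(x)$ and $\varphi(x+e_i)+\xi_i$. The unit cubes $x+[0,1]^d$ with $(x,i)\in\mathcal E_D$ lie in the dilate $D'$ of $D$ of side $n+C$. By stationarity, the first sum therefore has expectation at most
$$\sum_i\mathbb E\Big[\omega_i(0)\,\big|\{y\in D':-\xi\cdot y\in I_i(0)\}\big|\Big]\le(n+C)^{d-1}\,\mathbb E\sum_i\omega_i(0)|\xi_i+\nabla_i\varphi(0)| .$$

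If $g(x)\ne k(x)$, then $|\xi\cdot x|\le|\varphi(x)|+\sqrt d$. For $t\ge1$, at most $Ctn^{d-2}$ points of $S$ satisfy $|\xi\cdot x|\le t$. By stationarity again, the second term has expectation at most $Cn^{d-2}(1+\mathbb E|\varphi(0)|)$. Proposition 8 now yields
$$n^{1-d}\,\mathbb E\tau\le\beta_N(\xi)+\tilde O(n^{-\gamma}).\tag{5}$$

**Conclusion.** By (4) and (5), $\beta_N(\xi)-\beta_{N'}(\xi)=\tilde O(n^{-\gamma})$ whenever $N,N'\in[2dn,4dn]$. Summing over dyadic scales shows that $\beta_N$ converges. By (4) and (5) its limit is $\beta$, and
$$\beta_N(\xi)-\beta(\xi)=\tilde O(N^{-\gamma})\,|\xi|\qquad(\xi\in\mathbb R^d).\tag{6}$$
Theorem 2 follows from (5), from (6), and from (4) with $N\to\infty$. ∎

For completeness we check that $\beta$ is a norm. It is a seminorm with the lattice symmetries, so
$$\beta(\xi)\ge\beta(e_1)|\xi|_\infty.\tag{7}$$
Take $\xi=e_1$ and $D$ axis-parallel. Every left–right crossing of the box $[-L,L]^d$, with $L=\lfloor n/2\rfloor+1$, uses an edge of $\partial A$. Only $O(n^{d-2})$ edges of $\partial A$ in that box lie outside $\mathcal E_D$. So (F3) gives $\beta(e_1)>0$.

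## 6. Proof of Theorem 1

If $\Gamma$ is the box, regard it as a subgraph of $\mathbb T_N$ and give the extra edges independent weights. The fields of Section 4 are then available, while $T$, $J$ and $G$ still refer to $\Gamma$.

Put $n_\pm=n\pm2r$ for the box and $n_\pm=n$ for the torus, and let $\Omega_\pm=n_\pm\Omega$. The unit cubes centered at the points of $\Gamma$ tile $\Omega_0=(N/2)\Omega$. We have
$$\Omega_-\subset\Omega_0\subset\Omega_+,\qquad|\Omega_+\setminus\Omega_-|\le C\delta N^d.$$
For $u$ on $\Gamma$, let $\hat u$ be its extension to $\Omega_0$ that is constant on these cubes. Its total variation is $T(u)$.

Fix a smooth even probability density $\eta$ supported in $(-1,1)^d$. Set
$$\eta_r=r^{-d}\eta(\cdot/r),\qquad\chi=\eta_r*\mathbf 1_{[-1/2,1/2]^d}.$$
Then $\int\chi=1$, and $\sum_{x\in\mathbb Z^d}\chi(x-y)=1$ for every $y$. The derivatives of $\eta_r$ and $\chi$ are bounded by $Cr^{-d-1}$. Choose a constant $C_1\ge1$ with
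$$\sum_i\int|\chi(y-e_i)-\chi(y)|\,dy\le C_1/r.\tag{8}$$

From now on we use $G$ with $b=0$, $\lambda=C_1/r$ and $\kappa=K\log N$. Let $\mathcal G$ be the intersection of the events of Lemmas 4, 5 and 6. It holds w.o.p., and on it
$$\sup_{v\in\mathcal U_\kappa}|G(v)-\bar G(v)|=\tilde O(\delta N^{d-1}).\tag{9}$$

### 6.1 The upper bound on $\Phi_n$

Fix a Cheeger set $E$ and let $E_+=n_+E$. In $\Omega_+$ write $D\mathbf 1_{E_+}=\nu\sigma$, with $|\nu|=1$ and $\sigma$ a positive measure. Then
$$\int\beta(\nu)\,d\sigma=h|E|\,n_+^{d-1},\qquad\sigma(\Omega_+)\le CN^{d-1}.$$

For $x\in\Gamma$ put $v(x)=\int_{E_+}\chi(x-z)\,dz\in[0,1]$. On the edges of $\Gamma$,
$$\nabla_iv(x)=\int_0^1\!\!\int\chi(x+te_i-z)\,\nu_i(z)\,d\sigma(z)\,dt .$$
Hence $T(v)\le CN^{d-1}$, and $v\in\mathcal U_\kappa$.

The value $v(x)$ is the average of $\eta_r*\mathbf 1_{E_+}$ over the unit cube at $x$. The BV mollification estimate and the Poincaré inequality on unit cubes give $\|\hat v-\mathbf 1_{E_+}\|_{L^1(\Omega_0)}\le CrN^{d-1}$. Since $\operatorname{dev}_{\Omega_+}(\mathbf 1_{E_+})=|E|n_+^d$, we get
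$$\operatorname{dev}_\Gamma(v)\ge|E|n^d-C\delta N^d.\tag{10}$$

We next add correctors. Round unit vectors measurably to a finite $1/N$-net of the sphere, and let $\varphi_\nu$ denote the corrector of the rounded vector. By (6), the bounds of Proposition 8 hold for $\varphi_\nu$ with $\xi=\nu$ and with $\beta$ in place of $\beta_N$. Define
$$u(x)=v(x)+\int\chi(x-z)\,\varphi_{\nu(z)}(x)\,d\sigma(z).$$
By the discrete product rule,
$$\begin{aligned}|\nabla_iu(x)|\le{}&\int\chi(x-z)\,\big|\nu_i(z)+\nabla_i\varphi_{\nu(z)}(x)\big|\,d\sigma(z)\\&+\frac{C}{r^{d+1}}\int_{|z-x|_\infty\le2r}\big(1+|\varphi_{\nu(z)}(x+e_i)|\big)\,d\sigma(z).\end{aligned}$$
Multiply by $\omega_i(x)$, sum over edges and take expectations. Since $N^{-\gamma}=\delta^2$,
$$\mathbb EJ(u)\le\int\big(\beta(\nu)+\tilde O(\delta^2)\big)\,d\sigma+\tilde O(\delta^2N/r)\,N^{d-1}=h|E|n^{d-1}+\tilde O(\delta N^{d-1}).$$
Also $\mathbb E\|u-v\|_1=\tilde O(\delta^2N^d)$. So the nonnegative random variable
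$$X=J(u)+\lambda K\big(\|u-v\|_1+T(v)\big)$$
satisfies $\mathbb EX\le h|E|n^{d-1}+\tilde O(\delta N^{d-1})$.

By Markov's inequality, $X\le(1+1/N)\,\mathbb EX$ with probability at least $1/(N+1)$. This event must therefore meet $\mathcal G$. Fix one configuration in the intersection. Let $u'$ be obtained by truncating $u$ to $[0,1]$ and composing with $\pi$. By (3),
$$T(u')\le KX\le\kappa N^{d-1},\qquad J(u')+\lambda\|u'-v\|_1\le X.$$
Thus $G(v)\le X$ in this configuration. By (9) we obtain the deterministic inequality
$$\bar G(v)\le h|E|n^{d-1}+\tilde O(\delta N^{d-1}).$$

Now take any configuration in $\mathcal G$. By (9), $G(v)$ obeys the same bound. So the minimizer $w$ defining $G(v)$ satisfies
$$J(w)\le h|E|n^{d-1}+\tilde O(\delta N^{d-1}),\qquad\|w-v\|_1\le CrN^{d-1}.$$
By Lemma 5 and (10),
$$\operatorname{dev}_{\mathcal C}(w)\ge\operatorname{dev}_{\mathcal C}(v)-\|w-v\|_1\ge\theta|E|n^d-C\delta N^d.$$
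The first inequality in (1) now gives
$$n\Phi_n\le h/\theta+\tilde O(\delta)\quad\text{on }\mathcal G.\tag{11}$$

### 6.2 A uniform lower bound on the energy

**Proposition 9.** *On $\mathcal G$, for every $v\in\mathcal U_\kappa$, the function $U=\eta_r*\hat v$ on $\Omega_-$ satisfies*
$$\int_{\Omega_-}\beta(DU)\le J(v)+\tilde O(\delta N^{d-1}),\qquad\|U-\hat v\|_{L^1(\Omega_-)}=\tilde O(\delta N^d).$$

*Proof.* The second bound is the mollification estimate $\|U-\hat v\|_{L^1(\Omega_-)}\le CrT(v)$.

For the first, define $W_v(y)=\sum_x\chi(x-y)\nabla v(x)\in\mathbb R^d$ for $y\in\Omega_-$. We claim that
$$\bar G(v)\ge\int_{\Omega_-}\beta_N(W_v(y))\,dy\quad\text{for every }v:\Gamma\to\mathbb R.\tag{12}$$

Fix a deterministic $v$, and let $u$ be the random minimizer defining $G(v)$. Fix $y\in\Omega_-$, and let $f$ be the flow of Lemma 7 for $\xi=W_v(y)$. The support of $\chi(\cdot-y)$ stays away from the boundary of the box. Since $f$ is divergence free, summation by parts gives
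$$\sum_x\chi(x-y)\,f(x)\cdot\nabla(u-v)(x)=\sum_{x,i}(u-v)(x)\,f_i(x-e_i)\big[\chi(x-e_i-y)-\chi(x-y)\big].$$
Using $|f_i|\le\omega_i\le1$, we deduce
$$\begin{aligned}\sum_x\chi(x-y)\,f(x)\cdot\nabla v(x)\le{}&\sum_{x,i}\chi(x-y)\,\omega_i(x)|\nabla_iu(x)|\\&+\sum_{x,i}|u(x)-v(x)|\,\big|\chi(x-e_i-y)-\chi(x-y)\big|.\end{aligned}$$
The left side has expectation $\beta_N(W_v(y))$. The right side does not involve $f$. By (8), its integral over $y$ is at most $J(u)+\lambda\|u-v\|_1=G(v)$. This proves (12).

Next, $\partial_iU(y)=\sum_x\chi_i(x,y)\nabla_iv(x)$, where $\chi_i(x,y)$ is the average of $\eta_r(\cdot-y)$ over the face between the unit cubes at $x$ and $x+e_i$. This differs from $\chi(x-y)$ by at most $Cr^{-d-1}\mathbf 1\{|x-y|_\infty\le r+1\}$. Hence
$$\int_{\Omega_-}|DU-W_v|\le CT(v)/r,\qquad\int_{\Omega_-}|W_v|\le T(v).$$
Together with (6) and (12), these give $\int_{\Omega_-}\beta(DU)\le\bar G(v)+\tilde O(\delta N^{d-1})$ for all $v\in\mathcal U_\kappa$. Conclude by (9) and $G(v)\le J(v)$. ∎

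### 6.3 The lower bound on $\Phi_n$

Work on $\mathcal G$. Let $H$ attain $\Phi_n$, and put $v=\mathbf 1_H\circ\pi$. By (3) and (11),
$$J(v)=\Phi_n|H|\le C|H|/n,\qquad T(v)\le CK|H|/n.$$
In particular $v\in\mathcal U_\kappa$.

Both $\{v=1\}$ and $\{v=0\}$ have at least $|H|$ points. The relative isoperimetric inequality in $\Omega_0$ gives $T(v)\ge c|H|^{1-1/d}$. Therefore
$$|H|\ge c\,(n/K)^d.\tag{13}$$

We have $\operatorname{dev}_{\mathcal C}(v)=|H|$. Let $U=\eta_r*\hat v$. Lemma 5 and Proposition 9 give $\operatorname{dev}_{\Omega_-}(U)=|H|/\theta+\tilde O(\delta N^d)$. By Proposition 9 and the second inequality in (1),
$$\Phi_n|H|\ge\int_{\Omega_-}\beta(DU)-\tilde O(\delta N^{d-1})\ge\frac{h|H|}{\theta n}-\tilde O(\delta N^{d-1}).$$
Divide by $|H|/n$. By (13) this loses only a power of $\log n$, so $n\Phi_n\ge h/\theta-\tilde O(\delta)$.

Together with (11), this proves the estimate in part (a). By the Borel–Cantelli lemma, almost surely $\mathcal G$ holds for all large $n$, which gives almost sure convergence.

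### 6.4 The optimal sets

Keep the notation of §6.3, with $H=H_n$. On $\Omega$ define $V_n(y)=U(n_-y)$ and $A_n=\{y:\hat v(n_-y)=1\}$.

Lemma 5, applied with $g=v$ and $g=1$, gives
$$n^{-d}|H|=\theta|A_n|+\tilde O(\delta),\qquad|A_n|\le|\Omega|/2+\tilde O(\delta).$$
Proposition 9 and (11) give
$$\|V_n-\mathbf 1_{A_n}\|_{L^1(\Omega)}=\tilde O(\delta),\qquad\int_\Omega\beta(DV_n)\le h|A_n|+\tilde O(\delta).$$
By (13), all these errors are $o(|A_n|)$. Hence $|\{V_n>t\}|=(1+o(1))|A_n|$ uniformly for $t\in[1/3,2/3]$. The coarea formula and the relative isoperimetric inequality give $c|A_n|^{1-1/d}\le C|A_n|$. So $|A_n|\ge c$.

By BV compactness, every subsequence has a further subsequence along which $V_n$ and $\mathbf 1_{A_n}$ converge in $L^1$ to some $\mathbf 1_E$. We have $0<|E|\le|\Omega|/2$, and lower semicontinuity gives $P_\beta(E)\le h|E|$. Thus $E$ is a Cheeger set.

Finally, let $F$ be Lipschitz on $\overline\Omega$ with $|F|\le1$. The function $g(x)=v(x)F(x/n)$ has $T(g)=\tilde O(N^{d-1})$, with a constant depending on $F$. Lemma 5 gives, along the subsequence,
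$$n^{-d}\sum_{x\in H_n}F(x/n)\to\theta\int_EF .$$
This proves part (b). ∎

## 7. Proof of Theorem 3

Here $\Omega=(-1,1)^d$. A half-box has $P_\beta(E)/|E|=\beta(e_1)$, so it suffices to prove $h\ge\beta(e_1)$.

**The case $d=2$.** By (7) and smooth approximation, it is enough to show $\int_\Omega|DU|_\infty\ge\operatorname{dev}_\Omega(U)$ for $U$ smooth near $\overline\Omega$.

For almost every $t$, the set $\{U=t\}$ is a finite disjoint union of smooth closed curves and arcs ending on $\partial\Omega$. Each curve splits $\Omega$ into two pieces. Let $S_j$ be the smaller piece for the $j$-th curve, and let $L_j$ be the length of that curve in the sup norm. By parity, one of $\{U>t\}$ and $\{U<t\}$ is contained in $\bigcup_jS_j$. By the coarea formula, it remains to prove $|S_j|\le L_j$.

This is clear if $L_j\ge2$. Otherwise the curve does not join opposite sides. Reflecting in the sides it meets produces a closed curve of length $kL_j$, with $k\in\{1,2,4\}$, which encloses $k$ copies of one of the two pieces.

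A closed curve of sup-norm length $L$ encloses area at most $L^2/8$. Indeed, the oscillations of $x_1+x_2$ and $x_1-x_2$ along it sum to at most $L$, and the area is at most half their product. Hence $|S_j|\le kL_j^2/8\le L_j$.

This argument applies to any norm with the symmetries of the square. It therefore also disproves the conjecture in [G2, open problem (1)] that the planar optimizers are all quarter-Wulff shapes or their complements. Those sets are symmetric about a diagonal, and the half-square is not.

**The case $d\ge3$.** Suppose that $h<\beta(e_1)$ along a sequence $p_k\to1$, and let $E_k$ be corresponding Cheeger sets. The flow constant is continuous in the law of the weights, uniformly in the direction [RT], and it equals $|\xi|_1$ at $p=1$.

The relative isoperimetric inequality bounds $|E_k|$ from below. So a subsequence of $E_k$ converges in $L^1$ to a set $E$ with
$$\sum_i|D_i\mathbf 1_E|(\Omega)\le|E|,\qquad s:=2^{-d}|E|\in(0,1/2].$$

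Apply the Efron–Stein inequality to $\mathbf 1_E$ under the uniform measure on $\Omega$. On a coordinate line, the variance of $\mathbf 1_E$ is at most $1/4$ times its number of jumps. Therefore
$$s(1-s)\le\sum_i\mathbb E\operatorname{Var}_i\mathbf 1_E\le\tfrac14\,2^{1-d}\sum_i|D_i\mathbf 1_E|(\Omega)\le s/2 .$$
This forces $s=1/2$ and equality throughout. Equality in Efron–Stein means that $\mathbf 1_E$ is a sum of functions of one coordinate each. As it takes only two values, it depends on a single coordinate, and it then has exactly one jump. So we may assume $E=\{x_1>0\}$.

The set $E_k$ minimizes $F\mapsto P_\beta(F)-h\min(|F|,|\Omega\setminus F|)$, with $\beta$ and $h$ taken at $p_k$. Hence $P_\beta(E_k)\le P_\beta(F)+h|E_k\triangle F|$ for all $F$.

Let $x$ lie on the face $\{x_1=-1\}$ and put $m(\rho)=|E_k\cap B_\rho(x)|$. Take $F=E_k\setminus B_\rho(x)$ and use the relative isoperimetric inequality. This gives
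$$c\,m^{1-1/d}\le C(m'+m)$$
for almost every small $\rho$, with constants depending only on $d$. So $m'\ge c\,m^{1-1/d}$ on $(0,\rho_0)$ for some $\rho_0(d)<1$. Thus either $m(\rho_0/2)=0$ or $m(\rho_0)\ge c\rho_0^d$.

The second alternative fails for large $k$, uniformly in $x$, because $m(\rho_0)\le|E_k\triangle E|\to0$. So $E_k$ has measure zero near this face. Likewise its complement has measure zero near the opposite face. By (7),
$$P_\beta(E_k)\ge\beta(e_1)\,|D_1\mathbf 1_{E_k}|(\Omega)\ge\beta(e_1)2^{d-1}\ge\beta(e_1)|E_k|,$$
a contradiction. ∎
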